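# Optimal decay of large weak solutions of the compressible Navier–Stokes equations in the whole space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Lions–Feireisl finite energy weak solutions of the barotropic Navier–Stokes equations on $\mathbb R^d$, $d=2,3$, with positive density at infinity and adiabatic exponent $\gamma>d/2$. We prove that their energy tends to zero, with the algebraic rate of the linearized flow up to the sharp threshold $t^{-d/2-1}$. We also estimate the distance to the linearized flow, and for integrable data we compute $\lim t^{d/2}E(t)$. No smallness, regularity or pointwise bound on the density is assumed. The proof is a nonlinear version of the "hypocoercivity without confinement" method of Bouin, Dolbeault, Mischler, Mouhot and Schmeiser.

## 1. Introduction

### 1.1. Setting

Let $d\in\{2,3\}$ and consider
$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad 
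\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\mathcal Lu, \tag{1}
$$
with $(\rho,u)\to(1,0)$ at infinity. Here $\mathcal L=\mu\Delta+(\mu+\lambda)\nabla\operatorname{div}$, with $\mu>0$ and $2\mu+d\lambda\ge0$. Put $\nu=2\mu+\lambda$. We assume
$$
p\in C^1[0,\infty)\cap C^2(0,\infty),\quad p'>0\text{ on }(0,\infty),\quad 
\lim_{\rho\to\infty}\rho^{1-\gamma}p'(\rho)\in(0,\infty),\quad\gamma>d/2,
$$
and choose units in which $p'(1)=1$. The main example is $p=\rho^\gamma/\gamma$.

Write $a=\rho-1$, $m=\rho u$ and $U=(a,m)$. Define $H$ by $H''=p'/\rho$ and $H(1)=H'(1)=0$, and set
$$
E(t)=\int\frac{|m|^2}{2\rho}+H(\rho),\qquad 
D(u,v)=\int\mu\nabla u:\nabla v+(\mu+\lambda)\operatorname{div}u\operatorname{div}v .
$$
Note that $D(u,u)\ge\mu\|\nabla u\|_2^2$.

A *bounded energy weak solution* is a distributional solution of (1) with the following properties:

- $\rho\ge0$ and $u\in L^2_{\rm loc}([0,\infty);H^1)$;
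- $U$ is weakly continuous in time in $L^1_{\rm loc}$, with $U(0)=U_0$;
- $E(t)+\int_0^tD(u,u)\le E(0)<\infty$ for all $t$;
- for every $b\in C^1[0,\infty)$ that is constant for large arguments,
$$
\partial_tb(\rho)+\operatorname{div}(b(\rho)u)+(\rho b'(\rho)-b(\rho))\operatorname{div}u=0. \tag{2}
$$

As in [4], it is a *finite energy weak solution* if, in addition,
$$
E'+D(u,u)\le0\quad\text{in }\mathcal D'(0,\infty). \tag{3}
$$
The existence theory is due to Lions [3] and Feireisl–Novotný–Petzeltová [4]; see also [5, 6].

### 1.2. Previous results

Leray asked whether the energy of weak solutions of the incompressible equations in the whole space tends to zero. Kato and Masuda [8] showed that it does. Schonbek [9] obtained rates, and Wiegner [10] obtained the optimal rates and a comparison with the heat flow. For (1), the best results were the following.

*Small solutions in the whole space.* Optimal rates go back to Matsumura–Nishida [11], with precise asymptotics by Hoff–Zumbrun [12]. They have been extended to critical spaces [13], to data with large $L^2$ norm that are small in $\dot H^{1/2-\delta}\cap\dot H^3$ [14], and to discontinuous solutions of small energy [15].

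*Conditional results for large solutions.* He, Huang and Wang [16] obtained the heat rate in $\mathbb R^3$ for global smooth solutions. They assume $\inf\rho_0>0$, $\mu>\lambda/2$, and a Hölder bound on $\rho$ that is uniform in time. See also [17].

*Large weak solutions of finite mass.* Convergence without a rate is proved in [18, 6]. In bounded domains, exponential decay was proved by Fang–Zi–Zhang [19] for bounded densities and by Peng–Shi [20] in general. Potential forces are treated in [21, 22]. These proofs of rates use the Poincaré inequality and the Bogovskii operator. As noted in [16], this approach does not apply in the whole space.

To my knowledge, no decay rate was known for general large weak solutions in the setting of §1.1. Nor do I know of an earlier proof that $E(t)\to0$.

### 1.3. New results

The linearization of (1), for $V=(\sigma,v)$, is
$$
\partial_t\sigma+\operatorname{div}v=0,\qquad\partial_tv+\nabla\sigma=\mathcal Lv. \tag{4}
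$$
We write it as $\partial_t\widehat V=A(\xi)\widehat V$. Finite energy data lie only in $L^1+L^2$, so we remove their high frequencies. Fix a radial $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$, and define
$$
\widehat U_{\rm lin}(t,\xi)=e^{tA(\xi)}\chi(\xi)\widehat U_0(\xi),\qquad \ell(t)=\|U_{\rm lin}(t)\|_2^2 .
$$

For $V=(\sigma,v)$ small in $L^\infty$, put $n=(H')^{-1}(\sigma)=1+\sigma+O(\sigma^2)$. The natural substitute for $\frac12\|U-V\|_2^2$ is the relative energy
$$
R[V]=\int\tfrac12\rho|u-v|^2+H(\rho|n),\qquad H(\rho|n)=H(\rho)-H(n)-H'(n)(\rho-n).
$$
In particular $R[0]=E$.

**Theorem 1.** *Let $(\rho,u)$ be any finite energy weak solution on $\mathbb R^d$.*

*(a) $E(t)\to0$ as $t\to\infty$.*

*(b) Suppose $\ell(t)\le C_0(1+t)^{-\alpha}$ with $0<\alpha\le d/2+1$. Then $E(t)\le C(1+t)^{-\alpha}$ for all $t\ge0$. Moreover, for $t\ge t_*$,*
$$
R[U_{\rm lin}](t)\le C\begin{cases}t^{-2\alpha-d/2+1},&\alpha<1,\\ t^{-d/2-1}\log^2t,&\alpha=1,\\ t^{-d/2-1},&\alpha>1.\end{cases}
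$$
*The constants $C$ and $t_*$ depend only on $d,\mu,\lambda,p,\alpha,C_0$ and an upper bound for $E(0)$.*

These are exactly the exponents of Wiegner's incompressible theorem.

On unbounded domains, the classical constructions give only the integrated energy inequality; see [7], where (3) is obtained for finite mass. The next theorem shows that decaying solutions exist for all data. It does not assert that they satisfy (3).

**Theorem 2.** *Let $p=\rho^\gamma/\gamma$ with $\gamma>d/2$. Every initial datum of finite energy has a bounded energy weak solution for which (a) and (b) hold.*

**Theorem 3.** *The solutions in Theorems 1 and 2 have the following properties.*

*(i) For $0<\alpha\le d/2+1$, one has $E(t)=O(t^{-\alpha})$ if and only if $\int_{|\xi|\le r}|\widehat U_0|^2=O(r^{2\alpha})$ as $r\to0$. This holds with $\alpha=d(1/q-1/2)$ if $U_0\in L^q$, $1\le q<2$.*

*(ii) Suppose $U_0\in L^1$, and put $M_0=\int(\rho_0-1)$ and $J_0=\int m_0$. Then*
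$$
\lim_{t\to\infty}t^{d/2}E(t)=\frac{M_0^2+|J_0|^2/d}{2(4\pi\nu)^{d/2}}+\frac{(1-1/d)|J_0|^2}{2(8\pi\mu)^{d/2}} .
$$

*(iii) Suppose $p$ is convex, $E(0)>0$, and $\int_{|\xi|\le r}|\widehat U_0|^2=o(r^{d+2})$. Then $E(t)\asymp t^{-d/2-1}$ as $t\to\infty$.*

By (iii), the threshold $d/2+1$ cannot be raised.

### 1.4. Method and credit

For linear kinetic equations, Bouin, Dolbeault, Mischler, Mouhot and Schmeiser [1], following [2], add to the energy the corrector
$$\langle\text{flux},\nabla(1-\Delta)^{-1}\text{density}\rangle .$$
It is related to Kawashima's compensating function. It dissipates the density through the operator $K=-\Delta(1-\Delta)^{-1}$, which has no spectral gap. Their key observation is that this weak dissipation still absorbs every error term, so a Nash inequality can replace the Poincaré inequality.

We use this corrector with the density replaced by a bounded truncation of the *pressure*. Since $(1-\Delta)^{-1}$ has a positive kernel, the resulting dissipation has a sign for arbitrarily large densities. It also controls the energy of density concentrations (Lemma 2). With the viscous dissipation, it then absorbs all nonlinear errors without smallness (Lemma 3).

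Test functions built from truncated densities come from [3, 4], and Lyapunov functionals with density correctors appear in [19, 20]. We also use the relative energy of [23], Schonbek's Fourier splitting, and Wiegner's logarithmic weight. Parts (i) and (iii) of Theorem 3 are modelled on the incompressible results [24] and [25].

## 2. Preliminaries

### 2.1. Conventions

To prove Theorems 1 and 2 together, Sections 2–4 treat a finite energy weak solution on $(0,T)\times\Omega$ in two cases:

- $\Omega=\mathbb R^d$, $T=\infty$ and $\eta=0$;
- $\Omega=(\mathbb R/L\mathbb Z)^d$, $T<\infty$ and $\eta=1/L\le\eta_0(1+T)^{-2}$.

The small constant $\eta_0\le1$ and all implicit constants depend only on $d,\mu,\lambda,p$ and an upper bound for $E(0)$. They never depend on $L$ or $T$. In both cases $\eta^2\le(1+t)^{-4}$ for $t<T$.

The Sobolev, Bernstein and Calderón–Zygmund inequalities hold uniformly in $L\ge1$. By scaling, so does the Gagliardo–Nirenberg inequality
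$$
\|f\|_4^2\lesssim\|f\|_2^{2-d/2}\big(\|\nabla f\|_2+\eta\|f\|_2\big)^{d/2}. \tag{5}
$$
Let $\Pi_r$ be the Fourier projection onto $|\xi|\le r$. For $r\le1$ it is uniformly bounded from $L^1+L^2$ to $L^2$.

Put $G=(1-\Delta)^{-1}$ and $K=1-G=-\Delta G$. The operator $G$ is convolution over $\mathbb R^d$ with a positive, radially decreasing kernel $G(y)$. This kernel has integral one and an integrable gradient. We have
$$
\langle f,Kf\rangle=\|\nabla Gf\|_2^2+\|Kf\|_2^2,\qquad
\|Kf\|_{H^1}\le\|\nabla f\|_2,\qquad
\|\nabla^2Gf\|_q\lesssim\|Kf\|_q\le2\|f\|_q \tag{6}
$$
for each fixed $1<q<\infty$.

### 2.2. The truncated pressure

Put $P(\rho)=p(\rho)-p(1)$ and $\rho_\sharp=\rho\mathbf 1_{\rho>2}$. Fix a continuous $\theta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Define
$$
b(\rho)=\int_1^\rho\theta p',\qquad z=P-b,\qquad\kappa=\rho b'-b .
$$
The functions $b$ and $\kappa$ are bounded, and $b$ and $z$ are nondecreasing. Moreover,
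$$
|b|\asymp\min(|a|,1),\qquad |a|\lesssim|b|+\rho_\sharp,\qquad|b-a|\lesssim b^2+\rho_\sharp,\qquad|\kappa-1|\lesssim|b|, \tag{7}
$$
and $\rho^\gamma\mathbf 1_{\rho\ge4}\lesssim z\lesssim\rho_\sharp^\gamma$.

Uniformly for $n\in[3/4,5/4]$,
$$
H(\rho|n)\asymp(\rho-n)^2\mathbf 1_{\rho\le2}+\rho_\sharp^\gamma\asymp(b(\rho)-b(n))^2+\rho_\sharp^\gamma, \tag{8}
$$
and $|p(\rho)-p(n)-p'(n)(\rho-n)|\lesssim H(\rho|n)$. In particular, $\|U\|_{L^1+L^2}\lesssim\sqrt E$.

### 2.3. The dissipated quantities

From now on $V=(\sigma,v)$ is either $0$ or $U_{\rm lin}$. In both cases $V$ solves (4), has Fourier support in $B_1$, and satisfies $\|V\|_2\lesssim1$.

We work on a time interval where $\|V\|_\infty\le\varepsilon_0$. Here $\varepsilon_0\le1$ is small enough that $n\in[3/4,5/4]$. It will be reduced in Lemmas 2 and 3, and the constants in those proofs do not depend on it. Define
$$
R=R[V],\qquad w=u-v,\qquad\beta=b(\rho)-\sigma,\qquad\varphi=\nabla G\beta,\qquad Z=\int\rho_\sharp^\gamma,
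$$
$$
N=(E+\|V\|_2^2)^{1/2},\qquad\varepsilon=\|V\|_\infty N+\eta,
$$
$$
X=\|\nabla w\|_2+\varepsilon,\qquad Y^2=\langle\beta,K\beta\rangle+Z+\varepsilon^2,\qquad W^2=X^2+XY+\varepsilon_0^2Y^2 .
$$
On a first reading one may take $V=0$ and $\Omega=\mathbb R^d$, so that $\varepsilon=0$.

We have $\|V\|_4^2\le\varepsilon$ and $b(n)=\sigma+O(\sigma^2)$. Hence (8) gives
$$
Z\lesssim R\lesssim N^2\lesssim1,\qquad \|\beta\|_2^2+Y^2\lesssim R+\varepsilon^2\lesssim1,\qquad
\int H(\rho|n)\lesssim\|\beta\|_2^2+Y^2. \tag{9}
$$
We use $Y\lesssim1$ and $\|\beta\|_\infty\lesssim1$ freely.

Let $\gamma_0=\min(\gamma,2)$, let $\gamma_0'$ be its conjugate exponent, and put $q_0=2\gamma_0'\ge4$. Since $\gamma>d/2$, there is a finite $q_1>q_0$ with $H^1\subset L^{q_1}$. Note that $\|\rho_\sharp\|_{\gamma_0}\le Y^{2/\gamma_0}$ and $\|\rho_\sharp\|_1\le Z$.

Finally, split $u=u_1+u_2$ with $u_1=Kw$ and $u_2=Gw+v$.

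**Lemma 1.** *The following hold at almost every time.*

*(i) $\|w\|_2\lesssim\sqrt R+\|\nabla w\|_2$ and $\|w\|_4^2+\|u\|_4^2\lesssim X+X^2$.*

*(ii) $\|b\|_q^q\lesssim\langle\beta,K\beta\rangle+\varepsilon^2$ for each $4\le q<\infty$.*

*(iii) $\|\varphi\|_2\le Y$, $\|\varphi\|_\infty\lesssim1$, and $\|\nabla\varphi\|_q^q\lesssim Y^2$ for each $2\le q<\infty$.*

*(iv) $\|u_1\|_{H^1}\le X$ and $\;Y^2\|u_2\|_\infty^2+\|bu\|_2^2+\int\rho_\sharp|u|^2\lesssim W^2$.*

*Proof.* (i) The set $\{\rho<1/2\}$ has measure $\lesssim1$. Therefore $\|w\|_2^2\le4R+C\|w\|_4^2$. For small $\eta_0$, the first claim follows from (5) and Young's inequality.

Consequently $\|w\|_2\lesssim1+X$ and $\eta\|w\|_2\lesssim X$. By (5),
$$\|w\|_4^2\lesssim(1+X)^{2-d/2}X^{d/2}\le X+X^2 .$$
Also $\|v\|_4^2\le X$.

(ii) Put $Y_0^2=\langle\beta,K\beta\rangle+\varepsilon^2\lesssim1$. Since $K\beta$ is bounded, (6) gives $\|K\beta\|_4^4\lesssim Y_0^2$. By (5) and (6), $\|G\beta\|_4^4\lesssim Y_0^d\lesssim Y_0^2$. Also $\|\sigma\|_4^4\le\varepsilon^2$. As $b=K\beta+G\beta+\sigma$, the case $q=4$ follows. Larger $q$ follow because $b$ is bounded.

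(iii) Use (6), the boundedness of $\beta$, and the integrability of $\nabla G$.

(iv) The first bound is in (6). Next, $\|Gw\|_\infty\lesssim\|Gw\|_{W^{1,4}}\lesssim\|w\|_4$. Hence $\|u_2\|_\infty^2\lesssim X+X^2+\varepsilon_0^2$, and so $Y^2\|u_2\|_\infty^2\lesssim W^2$. Finally,
$$
\|bu\|_2^2\le\|b\|_4^2\|u\|_4^2\lesssim Y(X+X^2)\lesssim W^2,
$$
$$
\int\rho_\sharp|u|^2\lesssim\|\rho_\sharp\|_{\gamma_0}\|u_1\|_{q_0}^2+Z\|u_2\|_\infty^2\lesssim W^2.\qquad\square
$$

## 3. The hypocoercive inequality

**Lemma 2 (nonlinear coercivity).** *If $\varepsilon_0$ is small, then $\langle P-\sigma,K\beta\rangle\ge cY^2-C\varepsilon^2$.*

*Proof.* Since $P-\sigma=\beta+z$,
$$
\langle P-\sigma,K\beta\rangle=\langle\beta,K\beta\rangle+\langle z,Kb\rangle-\langle z,K\sigma\rangle .
$$
The last term is $O(\varepsilon_0Z)$. Regard $z\in L^1$ and $b\in L^\infty$ as functions of $x$. Symmetrization gives
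$$
\langle z,Kb\rangle=\frac12\int_\Omega\int_{\mathbb R^d}G(y)\,\big(z(x)-z(x+y)\big)\big(b(x)-b(x+y)\big)\,dy\,dx .
$$
The integrand is nonnegative, because $z$ and $b$ are nondecreasing functions of $\rho$.

The energy bound gives $|\{\rho>2\}|\le C_1$. Let $B$ be the ball of volume $2C_1$ centred at $0$. In the periodic case it fits in a period cell if $\eta_0$ is small. For every $x$, at least half of the points $y\in B$, in measure, satisfy $\rho(x+y)\le2$.

For such $y$, and for $\rho(x)\ge4$, the integrand is at least
$$(\inf_BG)\,(b|_{\rho=4}-b|_{\rho=2})\,z(x)\gtrsim\rho(x)^\gamma .$$
Thus $\int_{\rho\ge4}\rho^\gamma\lesssim\langle z,Kb\rangle$. By Lemma 1(ii),
$$\int_{2<\rho<4}\rho^\gamma\lesssim\|b\|_4^4\lesssim\langle\beta,K\beta\rangle+\varepsilon^2 .$$
Hence $Y^2\lesssim\langle\beta,K\beta\rangle+\langle z,Kb\rangle+\varepsilon^2$, and the term $O(\varepsilon_0Z)$ can be absorbed. $\square$

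Define the corrector
$$I=\langle m-v,\varphi\rangle=\big\langle m-v,\nabla(1-\Delta)^{-1}(b(\rho)-\sigma)\big\rangle .$$

**Lemma 3.** *If $\varepsilon_0$ is small, then $|I|\lesssim R+\varepsilon^2$, and $I'+cY^2\le CX^2$ in distributions.*

*Proof.* Write $m-v=\rho w+av$. Lemma 1(iii) gives $\int\rho|\varphi|^2\lesssim Y^2$. Therefore, by (9),
$$
|I|\lesssim\sqrt R\,Y+\|v\|_\infty(\sqrt E\,Y+Z)\lesssim R+\varepsilon^2 .
$$

*Step 1: the time derivative of $\varphi$.* By (2) and (4),
$$
\partial_t\beta=-\operatorname{div}(bu)-g,\qquad g=\kappa\operatorname{div}w+(\kappa-1)\operatorname{div}v .
$$
By (7) and Bernstein's inequality, $\|g\|_2\lesssim\|\nabla w\|_2+\|b\|_2\|v\|_\infty\lesssim X$. Put
$$\psi=\partial_t\varphi=-\nabla G\operatorname{div}(bu)-\nabla Gg .$$
From (6), Lemma 1 and $H^1\subset L^{q_0}$ we obtain $\|\psi\|_2\lesssim W$ and
$$
\|\psi\|_{q_0}\lesssim\|u_1\|_{q_0}+\|b\|_{q_0}\|u_2\|_\infty+\|g\|_2\lesssim X+Y^{1/\gamma_0'}\|u_2\|_\infty .
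$$
Hence
$$
\int\rho_\sharp|\psi|^2\le Y^{2/\gamma_0}\|\psi\|_{q_0}^2\lesssim X^2+Y^2\|u_2\|_\infty^2\lesssim W^2. \tag{10}
$$

*Step 2: the error terms.* We have
$$\partial_t(m-v)=-\operatorname{div}(\rho u\otimes u)-\nabla(P-\sigma)+\mathcal Lw ,$$
as well as $\operatorname{div}\varphi=-K\beta$ and $m-v=w+au$. This gives the following identity, justified in Step 3:
$$
I'+\langle P-\sigma,K\beta\rangle=\langle\rho u\otimes u,\nabla\varphi\rangle-D(w,\varphi)+\langle w,\psi\rangle+\langle au,\psi\rangle. \tag{11}
$$
Every term on the right is $O(W^2)$. Indeed, $|D(w,\varphi)|\lesssim XY$, and
$$
|\langle w,\psi\rangle|=|\langle\operatorname{div}w,\,G\operatorname{div}(bu)+Gg\rangle|\lesssim XW .
$$
By (7), (10) and Lemma 1(iv),
$$
|\langle au,\psi\rangle|\lesssim\|bu\|_2\|\psi\|_2+\Big(\int\rho_\sharp|u|^2\Big)^{1/2}\Big(\int\rho_\sharp|\psi|^2\Big)^{1/2}\lesssim W^2 .
$$
For the convective term, define $q\in(2,\infty)$ by $1/q=2/q_0-2/q_1$. Hölder's inequality and Lemma 1 give
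$$
\begin{aligned}
\int\rho|u|^2|\nabla\varphi|&\lesssim\|u\|_4^2\|\nabla\varphi\|_2+\|\rho_\sharp\|_{\gamma_0}\Big(\|u_1\|_{q_1}^2\|\nabla\varphi\|_q+\|u_2\|_\infty^2\|\nabla\varphi\|_{\gamma_0'}\Big)\\
&\lesssim(X+X^2)Y+X^2+Y^2\|u_2\|_\infty^2\lesssim W^2 .
\end{aligned}
$$
Lemma 2 and $\varepsilon\le X$ now yield
$$I'+cY^2\le C(X^2+XY+\varepsilon_0^2Y^2).$$
Choose $\varepsilon_0$ small and apply Young's inequality.

*Step 3: justification of (11).* Let $\omega_j$ be a sequence of spatial mollifiers. Both $\omega_j*(m-v)$ and $\varphi$ belong to $W^{1,1}_{\rm loc}$ in time, with values in $L^2$. The product rule gives (11) with the first factor of every pairing mollified.

Split these first factors according to $\rho\le2$ and $\rho>2$. Each piece is then in Hölder duality with its second factor:

- $z\in L^1$ is paired with $K\beta\in L^\infty$;
- $\rho_\sharp u\otimes u\in L^{q'}$ is paired with $\nabla\varphi\in L^q$;
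- $a\mathbf 1_{\rho>2}u\in L^{q_0'}$ is paired with $\varphi$ or $\psi$, both in $L^{q_0}$;
- all remaining pairings are in $L^2\times L^2$.

Each product of norms is $\lesssim1+\|u\|_{H^1}^2$, which is locally integrable in time. Dominated convergence allows $j\to\infty$. $\square$

**Lemma 4.** *In distributions, $R'+cX^2\le C\big(\|\nabla V\|_\infty N\sqrt R+\varepsilon^2\big)$.*

*Proof.* Put $H^*(\sigma)=\sigma(n-1)-H(n)$, so that $(H^*)'=n-1$. Then
$$
R-E=\int-m\cdot v+\tfrac12\rho|v|^2-a\sigma+H^*(\sigma). \tag{12}
$$
The field $V$ and all its derivatives lie in $L^2\cap L^\infty$. The functions $U$, $P$, $\rho u\otimes u$ and $\nabla u$ lie in $L^1+L^2$. We may therefore test (1) with $v$, $|v|^2/2$ and $\sigma$. Using $\partial_t\sigma=-\operatorname{div}v$, we find
$$
(R-E)'=D(u,v)+\int-\rho w\cdot\partial_tv-\rho(u\cdot\nabla v)\cdot w-m\cdot\nabla\sigma+(\rho-n-P)\operatorname{div}v .
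$$
Insert $\partial_tv=-\nabla\sigma+\mathcal Lv$, use $n\nabla\sigma=\nabla p(n)$, and add (3). This gives
$$
\begin{aligned}
R'+D(w,w)\le-\int\Big\{&\rho(u\cdot\nabla v)\cdot w+aw\cdot\mathcal Lv+(\rho-n)v\cdot\nabla\sigma\\
&+\big[p(\rho)-p(n)-(\rho-n)\big]\operatorname{div}v\Big\}.
\end{aligned}
$$
By (8), (9) and Lemma 1(i),
$$
\int\rho|u||w|+\int|\rho-n||V|\lesssim N\sqrt R,\qquad\|aw\|_1\lesssim N(\sqrt R+\|\nabla w\|_2).
$$
The square bracket is $O(H(\rho|n)+|\sigma||\rho-n|)$, so its $L^1$ norm is $\lesssim N\sqrt R$.

Bernstein's inequality gives $\|\mathcal Lv\|_\infty\lesssim\|\nabla V\|_\infty\lesssim\|V\|_\infty$. The right-hand side is therefore at most
$$C\|\nabla V\|_\infty N\sqrt R+C\varepsilon\|\nabla w\|_2 .$$
Young's inequality completes the proof. $\square$

The next estimate plays the role of Nash's inequality.

**Lemma 5.** *For $0<r\le1$, $\;r^2R\lesssim X^2+Y^2+r^2\|\Pi_r(U-V)\|_2^2$.*

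*Proof.* We have $\int\rho_\sharp|w|^2\lesssim W^2+Z$. So (9) gives $R\lesssim\|(\beta,w)\|_2^2+X^2+Y^2$. By Plancherel's formula,
$$\|(1-\Pi_r)(\beta,w)\|_2^2\le2r^{-2}(X^2+Y^2).$$
For the low frequencies, use $(\beta,w)=U-V+(b-a,-au)$. By (7) and Lemma 1,
$$
\|(b-a,au)\|_{L^1+L^2}\lesssim\|b\|_4^2+Z+\|bu\|_2+\|\rho_\sharp u\|_1\lesssim X+Y.\qquad\square
$$

**Proposition 6.** *There are $\delta,c_0>0$ such that $\mathcal H=R+\delta I$ satisfies $|\mathcal H-R|\le\frac12(R+\varepsilon^2)$. Moreover, for every smooth function $r(t)\in(0,1]$,*
$$
\mathcal H'+c_0r^2\mathcal H\le C\Big(r^2\|\Pi_r(U-V)\|_2^2+\varepsilon^2+r^{-2}\|\nabla V\|_\infty^2N^2\Big). \tag{13}
$$

*Proof.* For small $\delta$, Lemmas 3 and 4 give the first claim and
$$
\mathcal H'+c(X^2+Y^2)\le C\big(\|\nabla V\|_\infty N\sqrt R+\varepsilon^2\big).
$$
Apply Lemma 5 on the left. Absorb the factor $\sqrt R$ by Young's inequality, and use $\mathcal H\le2R+\varepsilon^2$. $\square$

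## 4. Proof of Theorem 1

### 4.1. Low frequencies

Under (4), the part of $\widehat v$ orthogonal to $\xi$ is multiplied by $e^{-\mu|\xi|^2t}$. With $k=|\xi|$ and $y=\widehat v\cdot\xi/k$, the remaining part solves
$$
\widehat\sigma'=-iky,\qquad y'=-ik\widehat\sigma-\nu k^2y. \tag{14}
$$
The quantity $J=\operatorname{Re}(ik\widehat\sigma\bar y)$ satisfies $J'=k^2(|y|^2-|\widehat\sigma|^2-\nu J)$. Adding a small multiple of $J$ to the energy gives the upper bound in
$$
e^{-\nu|\xi|^2t}|f|\le|e^{tA(\xi)}f|\le Ce^{-c|\xi|^2t}|f|,\qquad|\xi|\le1,\ t\ge0. \tag{15}
$$
The lower bound follows from the energy identity. On $\mathbb R^d$, dominated convergence then gives $\ell(t)\to0$.

The nonlinear solution $U$ solves (4) with the momentum forcing
$$
F=-\operatorname{div}\mathbb F-\mathcal L(au),\qquad\mathbb F=\rho u\otimes u+(P-a)\,\mathrm{Id}.
$$
By (8) and Lemma 1(i) with $V=0$,
$$
\|\mathbb F\|_1\lesssim E,\qquad\|au\|_1\lesssim E+\|\nabla u\|_2^2. \tag{16}
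$$
After the frequency cutoff $\chi$, this system is an ordinary differential equation in $L^2$. Hence, for $|\xi|\le1/2$,
$$
\widehat U(t)-\widehat U_{\rm lin}(t)=\int_0^te^{(t-s)A(\xi)}(0,\widehat F(s))\,ds. \tag{17}
$$
Put $\Phi(t)=1+\int_0^tE$. Since $\int_0^T\|\nabla u\|_2^2\lesssim1$, the right side of (17) is $O(|\xi|\Phi(t))$. Therefore
$$
\|\Pi_r(U-U_{\rm lin})(t)\|_2^2\lesssim r^{d+2}\Phi(t)^2,\qquad r\le1/2. \tag{18}
$$
This also holds on the torus. There the zero mode contributes nothing, and the number of nonzero modes with $|\xi|\le r$ is $O((Lr)^d)$.

Below, $\tau=t+t_0$, where $t_0\ge e$ is fixed so that both our choices of $r(t)$ are at most $1/2$. Since $|\mathcal H|\lesssim1$, we can integrate (13) from the left endpoint of the time interval. This gives bounds for almost every $t$. They extend to every $t$, because $E$ and $R$ are lower semicontinuous in time by convexity and weak continuity.

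### 4.2. Decay to zero

Take $V=0$. Then (13) and (18) give
$$
\mathcal H'+c_0r^2\mathcal H\le C\big(r^2\ell+r^{d+4}\Phi^2+\tau^{-4}\big). \tag{19}
$$
Choose $r^2=3/(c_0\tau\log\tau)$. Since $\Phi\lesssim\tau$ and $d\ge2$,
$$(\mathcal H\log^3\tau)'\le C\tau^{-1}(\ell\log^2\tau+1).$$
Integration yields
$$
E(t)\lesssim\frac1{\log^2\tau}+\frac1{\log^3\tau}\int_0^t\frac{\ell(s)\log^2(s+t_0)}{s+t_0}\,ds. \tag{20}
$$
On $\mathbb R^d$ we have $\ell\to0$, so this proves (a).

### 4.3. The rate

Assume $\ell(t)\le C_0(1+t)^{-\alpha}$ on $[0,T)$. Constants may now depend on $\alpha$ and $C_0$. By (20), $E\lesssim\log^{-2}\tau$, and hence $\Phi\lesssim\tau\log^{-2}\tau$.

Choose $r^2=4/(c_0\tau)$ in (19), multiply by $\tau^4$, and integrate. Since $\Phi\ge1$ is nondecreasing,
$$
\Phi'=E\lesssim\tau^{-\alpha}+\tau^{-d/2-1}\Phi^2\lesssim\tau^{-\alpha}+\frac{\Phi}{\tau\log^2\tau}. \tag{21}
$$
The coefficient $1/(\tau\log^2\tau)$ is integrable. Gronwall's lemma gives
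$$\Phi\lesssim\Phi_\alpha:=1+\int_0^t(1+s)^{-\alpha}ds .$$
For $0<\alpha\le d/2+1$ we have $\tau^{-d/2-1}\Phi_\alpha^2\lesssim\tau^{-\alpha}$. Thus (21) gives $E\lesssim\tau^{-\alpha}$.

### 4.4. Comparison with the linear flow

Take $V=U_{\rm lin}$. By (15) and the Cauchy–Schwarz inequality in $\xi$,
$$
\|\nabla^jV(t)\|_\infty\lesssim\tau^{-d/4-j/2}\|V(t/2)\|_2\lesssim\tau^{-d/4-j/2-\alpha/2},\qquad j=0,1.
$$
On the torus this uses $L^2\ge1+t$. Hence $\|V\|_\infty\le\varepsilon_0$ for all $t\ge t_*$, for some $t_*\ge2$.

Keep $r^2=4/(c_0\tau)$. We have $N^2\lesssim\tau^{-\alpha}$ and $\Phi_\alpha\gtrsim\max(1,\tau^{1-\alpha})$. By (18), the right side of (13) is therefore at most
$$
C\big(\tau^{-d/2-2}\Phi_\alpha^2+\tau^{-2\alpha-d/2}+\tau^{-4}\big)\lesssim\tau^{-d/2-2}\Phi_\alpha^2 .
$$
Multiply by $\tau^4$ and integrate from $t_*$. Since $R\le2\mathcal H+\varepsilon^2$, we obtain
$$R\lesssim\tau^{-d/2-1}\Phi_\alpha^2 .$$
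This is the bound in (b). $\square$

**Remark.** Inequality (3) was used only in Lemma 4. So for every bounded energy weak solution on $\mathbb R^d$, Lemma 3 with $V=0$ gives $\int_0^\infty(X^2+Y^2)<\infty$. Apply Lemma 5 and (18) with $r^2=h/t$, where $0<h\le1$ and $t\ge4$:
$$
\frac1t\int_t^{2t}E\lesssim\frac1h\int_t^\infty(X^2+Y^2)+\ell(t)+h^2 .
$$
Thus $t^{-1}\int_t^{2t}E\to0$ even without (3).

## 5. Proof of Theorem 2

We use two facts from the Lions–Feireisl theory for $p=\rho^\gamma/\gamma$, $\gamma>d/2$. Let $Q_L=(-L/2,L/2)^d$.

**Existence on tori** [3, 4, 5]. Every periodic datum of finite energy has a global finite energy weak solution.

**Compactness on invading domains** ([3], [5], [6, Chapter 7]). Let $(\rho_L,u_L)$ solve (1) and (2) in $(0,\infty)\times Q_L$ with data $U_0|_{Q_L}$. Suppose the energies are uniformly bounded, and $u_L$ is bounded in $L^2(0,T;H^1(Q_L))$ for each $T$. Then a subsequence converges, as $L\to\infty$, to a solution of (1) and (2) on $\mathbb R^d$ with datum $U_0$. The convergence is weak in $L^2_{\rm loc}H^1_{\rm loc}$ for $u_L$, and weak in $L^1_{\rm loc}$ at each time for $U_L$.

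Take periodic solutions with data $U_0|_{Q_L}$. Their energies are at most $E(0)$, and Lemma 1(i) supplies the $H^1$ bound. Let $(\rho,u)$ be a limit. By lower semicontinuity it is a bounded energy weak solution.

Let $V_L$ be the periodic version of $U_{\rm lin}$. It is the convolution of the periodic datum with the kernel of $\chi(\xi)e^{tA(\xi)}$. This kernel is bounded in the Schwartz class for $t\in[0,T]$. It follows that
$$
V_L\mathbf 1_{Q_L}\to U_{\rm lin}\quad\text{in }C([0,T];L^2(\mathbb R^d)). \tag{22}
$$
Indeed, for compactly supported $U_0$ this follows from the rapid decay of the kernel. The general case follows by density, since the maps $U_0\mapsto V_L(t)\mathbf 1_{Q_L}$ are uniformly bounded from $L^1+L^2$ to $L^2$.

Fix $T$. For large $L$, Section 4 applies on $[0,T)$. By (22) and lower semicontinuity, (20) passes to the limit. Since $T$ is arbitrary, (a) holds.

Under the hypothesis of (b), (22) gives $\|V_L(t)\|_2^2\le2C_0(1+t)^{-\alpha}$ on $[0,T]$ for large $L$. Both estimates in (b) then hold for the periodic solutions, with constants independent of $L$ and $T$.

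The estimate for $E$ passes to the limit as before. For $R$, restrict the nonnegative integrand to a ball and use (12). The right side of (12) converges, for two reasons: $U_L(t)$ converges weakly in $L^{2\gamma/(\gamma+1)}_{\rm loc}$, and $V_L(t)$ is uniformly bounded and converges in every $L^q_{\rm loc}$ with $q<\infty$. Letting the ball grow proves (b). $\square$

## 6. Proof of Theorem 3

The arguments below use (a) and (b) but not (3). They therefore apply to the solutions of both theorems.

**(i)** Suppose $\|\Pi_rU_0\|_2^2=O(r^{2\alpha})$. Summing (15) over dyadic shells gives $\ell(t)=O(t^{-\alpha})$, and (b) applies.

Conversely, suppose $E(t)=O(t^{-\alpha})$, so that $\Phi\lesssim\Phi_\alpha$. For $t\ge4$ and $r=t^{-1/2}$, (15) and (18) give
$$
\|\Pi_rU_0\|_2^2\lesssim\|\Pi_rU_{\rm lin}(t)\|_2^2\lesssim E(t)+t^{-d/2-1}\Phi_\alpha(t)^2\lesssim r^{2\alpha}.
$$
The statement about $L^q$ data follows from the Hausdorff–Young and Hölder inequalities.

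**(ii)** Here (b) holds with $\alpha=d/2$. Take $V=U_{\rm lin}$. We have
$$U-V=(\rho-n+O(\sigma^2),\,\rho w+av),$$
so $\|U-V\|_{L^1+L^2}\lesssim\sqrt R+\varepsilon$. Also $H^*(\sigma)=\sigma^2/2+O(|\sigma|^3)$. Hence (12) gives
$$
E-\tfrac12\|V\|_2^2=R+\langle U-V,V\rangle+O(\varepsilon N)=O\big(N(\sqrt R+\varepsilon)\big)=o(t^{-d/2}).
$$

It remains to compute the limit of $t^{d/2}\ell(t)$. The matrix of (14) equals $-\frac12\nu k^2\,\mathrm{Id}+B$, where $B^2=-\omega^2\,\mathrm{Id}$ and $\omega^2=k^2-\nu^2k^4/4$. For small $k$,
$$e^{tB}=\cos(\omega t)\,\mathrm{Id}+\omega^{-1}\sin(\omega t)B ,\qquad
\omega^{-1}B=-i\begin{pmatrix}0&1\\1&0\end{pmatrix}+O(k).$$
So $e^{tB}$ differs from a unitary matrix by $O(k)$, uniformly in $t$.

The function $\widehat U_0$ is bounded and continuous, with $\widehat U_0(0)=(M_0,J_0)$. Substitute $\xi=\zeta/\sqrt t$ and write $e_\zeta=\zeta/|\zeta|$. By dominated convergence, $t^{d/2}\ell(t)$ tends to
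$$
\int\Big[e^{-\nu|\zeta|^2}\big(M_0^2+(J_0\cdot e_\zeta)^2\big)+e^{-2\mu|\zeta|^2}\big(|J_0|^2-(J_0\cdot e_\zeta)^2\big)\Big]\frac{d\zeta}{(2\pi)^d}.
$$
Evaluating the Gaussian integrals proves (ii).

**(iii)** The upper bound follows from (i). In particular $E$ is integrable in time. By (16), the matrix $\mathbb M=\int_0^\infty\!\int\mathbb F\,dx\,dt$ is well defined.

Convexity gives $P\ge a$, so
$$\operatorname{tr}\mathbb M\ge\int_0^\infty\!\!\int\rho|u|^2>0 .$$
The last inequality is strict because otherwise $m\equiv0$. Then $\rho$ and $E$ would be constant in time, contradicting (a).

Let $|\zeta|\le1$ and $\xi=\zeta/\sqrt t$. By (15), $|e^{-sA(\xi)}|\le e^\nu$ for $0\le s\le t$. For fixed $s$, this matrix tends to the identity as $t\to\infty$. By (16), (17) and dominated convergence,
$$
\sqrt t\,\Big(e^{-tA(\xi)}\widehat U(t,\xi)-\widehat U_0(\xi)\Big)=\int_0^te^{-sA(\xi)}\big(0,\sqrt t\,\widehat F(s,\xi)\big)\,ds\longrightarrow(0,-i\,\mathbb M\zeta)
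$$
in $L^2(|\zeta|\le1)$. By hypothesis, $\sqrt t\,\widehat U_0(\zeta/\sqrt t)\to0$ in the same space. Since $E(t)\gtrsim\|\Pi_{t^{-1/2}}U(t)\|_2^2$, we conclude that
$$
\liminf_{t\to\infty}t^{d/2+1}E(t)\gtrsim\int_{|\zeta|\le1}|\mathbb M\zeta|^2\,d\zeta>0.\qquad\square
$$
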